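# SRB measures of convex projective manifolds beyond strict convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Foulon and Kim describe the SRB measure of the Hilbert geodesic flow of a closed, strictly convex projective manifold, where the flow is Anosov. We remove strict convexity and, in rank one, replace compactness by finite volume. The measure is given by a closed formula, is mixing, and attracts Lebesgue-almost every orbit. For closed manifolds we compute its entropy in terms of mixed volumes, extend the prime orbit theorem to all rank-one manifolds, and show that $n$ explicit linear forms in the logarithms of the singular values have critical exponent exactly one.

## 1. Introduction

### Setting

Let $n\ge2$. Let $o^*$ be the first coordinate on $\mathbb R^{n+1}$, and identify $\mathbb R^n$ with $\{o^*=1\}$, with origin $o=(1,0,\dots,0)$. Let $\Omega\subset\mathbb R^n$ be a bounded convex open set containing $o$, with polar body $\Omega^\circ$, and let $\mathcal C$ be the open cone over $\Omega$. We call $\Omega$ *irreducible* if $\mathcal C$ is not a direct sum of two nonzero cones.

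We identify $\operatorname{Aut}(\Omega)$ with the linear maps of determinant $\pm1$ preserving $\mathcal C$. We write $gx$ for the linear action and $g\cdot x$ for the projective action. The moduli of the eigenvalues and the singular values of $g$, in decreasing order, are $\lambda_i(g)$ and $\sigma_i(g)$.

Let $\Gamma<\operatorname{Aut}(\Omega)$ be discrete and torsion-free, and let $M=\Gamma\backslash\Omega$. The Hilbert metric is $d$. The geodesic flow $\phi_t$ on the unit tangent bundle $SM$ follows straight lines.

A point of $\partial\Omega$ is *smooth* if it has a unique supporting hyperplane. It is *regular* if it is smooth and lies in no nontrivial segment of $\partial\Omega$. Following Islam [Is], an element has *rank one* if it translates along a line with regular endpoints, and $M$ has rank one if $\Gamma$ contains such an element. By Zimmer's theorem [Zi], if $M$ is closed and $\Omega$ is irreducible, then $M$ has rank one or $\Omega$ is symmetric. Closed rank-one manifolds that are not strictly convex exist in every dimension $n\ge3$ [Be2, BV].

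### Previous results

If $M$ is closed, the flow is Anosov exactly when $\Omega$ is strictly convex [Be1]. In that case Foulon and Kim [FK, Theorem 2.1] show that the SRB current is an unspecified Hölder function times the product of the Lebesgue measures of $\partial\Omega$ and of the dual boundary. They also show [FK, Theorem 2.5] that the number of conjugacy classes with
$$\chi(\gamma):=n\log\lambda_1(\gamma)+\log\lambda_{n+1}(\gamma)\le T$$
is asymptotic to $e^T/T$. The exponent one goes back to Potrie–Sambarino [PS] (see also [PSW]), and the counting method to Sambarino [Sa]. The SRB entropy was known to vary continuously with the structure [FK2].

Without strict convexity, Bray [Br], Blayac [Bl2] and Blayac–Zhu [BZ] treat the measure of maximal entropy and counting by Hilbert length. Their results do not describe Lebesgue-typical orbits. The counting theory for more general cocycles in [BCZZ] requires a convergence action. The Riemannian analogue of our main theorem, ergodicity of the Liouville measure in rank one, is a long-standing problem; see [LL] for recent progress.

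### New results

Let $\mathcal N$ be the compact space of pairs $p=(\xi_p,\alpha_p)$, where $\xi_p\in\partial\Omega$ and $\alpha_p$ is a linear form, positive on $\Omega$, with $\alpha_p(o)=1$ and $\alpha_p(\xi_p)=0$. On $\mathbb R^n$ we have $\alpha_p(x)=1-y_p^{\mathsf T}x$ with $y_p\in\partial\Omega^\circ$.

Let $\mu$ and $\nu$ be the cone measures $E\mapsto n\operatorname{vol}([0,1]E)$ of $\partial\Omega$ and $\partial\Omega^\circ$. Almost every boundary point of a convex body is smooth, so both lift uniquely to $\mathcal N$. Put $\langle p,q\rangle=\alpha_p(\xi_q)$. On $\mathcal G=\{(p,q):\xi_p\neq\xi_q,\ (\xi_p,\xi_q)\subset\Omega\}$ define
$$d\Theta=G(p,q)\,d\nu(p)\,d\mu(q),\qquad G(p,q)=\frac{\langle q,p\rangle}{\langle p,q\rangle^{n}}.\tag{1}$$

For $x\in\Omega$ let $K_x=(\Omega-x)^\circ$. With $V$ the mixed volume, set
$$A=\int_M\operatorname{vol}(K_x)\,dx,\qquad B=\int_MV(K_x,\dots,K_x,-K_x)\,dx.$$
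Both densities are $\operatorname{Aut}(\Omega)$-invariant (§2).

**Theorem A.**

1. The current $\Theta$ is $\operatorname{Aut}(\Omega)$-invariant. Its product with Hilbert length is the flow-invariant measure $\tilde m$ on $S\Omega$ given by
$$\int H\,d\tilde m=\int_\Omega\int_{\partial K_x}H(x,-\mathbf n)\,dS\,dx.\tag{2}$$
Here $\mathbf n$ is the outer unit normal, and $H$ is extended to $T\Omega$ so as to be positively homogeneous of degree one. The induced measure $m$ on $SM$ has mass $\frac n2(A+B)$, which is finite exactly when $M$ has finite volume.
2. If $M$ has finite volume and $\Omega$ is not an ellipsoid, the image of $\nu$ in $\partial\Omega$ is singular with respect to Lebesgue measure.

When $m$ is finite, write $\bar m$ for its normalization. The following is the main theorem.

**Theorem B.** Suppose that $M$ is closed and $\Omega$ is irreducible, or that $M$ has finite volume and rank one.

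1. The flow is mixing for $\bar m$.
2. Lebesgue-almost every forward orbit in $SM$ equidistributes to $\bar m$, so $\bar m$ is the unique physical measure. For every absolutely continuous probability measure $\rho$ on $SM$, $(\phi_t)_*\rho\to\bar m$ as $t\to+\infty$. The action of $\Gamma$ on $\partial\Omega$ is ergodic for Lebesgue measure.
3. In rank one, $\mu$ and $\nu$ are concentrated on regular points.

Theorems A and B contain [FK, Theorem 2.1], with the Hölder function made explicit. They also cover all strictly convex manifolds of finite volume (Remark 3.5).

Irreducibility cannot be dropped. If $\mathcal C=\mathcal C_1\oplus\mathcal C_2$, a finite-index subgroup preserves the disjoint open subsets $\partial\mathcal C_1\times\mathcal C_2$ and $\mathcal C_1\times\partial\mathcal C_2$ of the boundary.

**Theorem C.** If $M$ is closed and $\Omega$ is irreducible, then
$$h(\bar m)=2\,\frac{nA-B}{A+B}.$$

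For surfaces this reads $h(\bar m)=3\,\mathrm{Area}_{\rm Funk}/\mathrm{Area}_{\rm Hilbert}-2$, with Holmes–Thompson areas.

**Theorem D.** If $M$ is closed and has rank one, then, counting all conjugacy classes,
$$\#\{[\gamma]:\chi(\gamma)\le T\}\sim\frac{e^T}{T}.$$
Moreover
$$\#\Big\{g\in\Gamma:\frac{o^*(go)^n}{o^*(g^{-1}o)}\le e^T\Big\}\sim\frac{n\operatorname{vol}(\Omega)\operatorname{vol}(\Omega^\circ)}{nA-B}\,e^T.$$

For $1\le j\le n$ put
$$D_j=\sum_{i\le j}\log\frac{\sigma_1}{\sigma_i}+\sum_{i>j}\log\frac{\sigma_i}{\sigma_{n+1}}.$$
Thus $D_n$ is the singular-value version of $\chi$. Tamburelli [Ta] recently proved that each $D_j$ grows linearly on $\Gamma$ when $M$ is closed and $\Omega$ is irreducible. We find the exact exponents.

**Theorem E.** If $M$ is closed and $\Omega$ is irreducible, then for every $1\le j\le n$ the series $\sum_{g\in\Gamma}e^{-sD_j(g)}$ converges if and only if $s>1$.

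To my knowledge, Theorem C and the cases $1<j<n$ of Theorem E are new even for strictly convex $\Omega$.

### Sources of the ideas

The measure $m$ is a time change of the Liouville measure of the reverse Funk metric, whose projective invariance properties were brought out by Faifman [Fa]. Lemma 3.2 adapts a recurrence argument from rank-one geometry [Kn, Bl2]. The mixing proof follows Babillot [Ba] and Coudène [Co]. We use a version of Sullivan's shadow lemma, and we pass from mixing to counting in the manner of Margulis and Roblin [Ro]. The rescaling arguments go back to Benzécri [Bz] and Benoist [Be1]. Standard facts on convex bodies are in [Sc].

## 2. The invariant measure

Write $x\le y$ if $y-x\in\overline{\mathcal C}$. Put
$$\omega(g)=\log o^*(go),\qquad J(g)=n\omega(g)-\omega(g^{-1}),\qquad |g|=d(o,g\cdot o).$$
We use four standard facts.

**(H1)** We have $d(x,y)=\frac12\log\min\{st:x\le sy,\ y\le tx\}$. For $x,y\in\Omega$, necessarily $s,t\ge1$. Hence $y\le e^{2d(x,y)}x$, and rays $[x,\xi)$ and $[y,\xi)$ stay within $d(x,y)$ of each other. If $x_k\in\Omega$ tends to an extreme point $\xi$, and $y_k\in\Omega$ satisfies $y_k\le Cx_k$, then $y_k\to\xi$.

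**(H2)** A linear map $L$ preserving $\overline{\mathcal C}$ has $\|L\|\asymp o^*(Lo)$. Hence $\omega=\log\sigma_1+O(1)$ and $2|g|=\omega(g)+\omega(g^{-1})+O(1)$. Consequently, if $|gh|\ge|g|+|h|-O(1)$, then $\omega(gh)=\omega(g)+\omega(h)+O(1)$. The same then holds for the inverses, so $J(gh)=J(g)+J(h)+O(1)$.

**(H3)** Two straight unit-speed segments of equal length stay within the sum of their initial and final distances ([Cr, Lemma 8.3], [Bl1, Appendix A]).

**(H4)** Suppose that projective images of $(\Omega,x_k)$ converge to a pointed properly convex domain $(\Omega',x')$, and that $x_k$ stays in a compact set modulo $\Gamma$. Then $\Omega'$ is projectively equivalent to $\Omega$ [Bz].

Let $g\alpha=\alpha\circ g^{-1}$. The group acts on $\mathcal N$ after renormalization, with cocycles
$$u(g,p)=\log o^*(g\xi_p),\qquad u^*(g,p)=\log\alpha_p(g^{-1}o).$$
Thus
$$\langle gp,gq\rangle=e^{-u^*(g,p)-u(g,q)}\langle p,q\rangle.\tag{3}$$
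The dual domain $\Omega^*$ consists of the forms positive on $\overline\Omega$ with $\alpha(o)=1$. Passing to it exchanges $\xi$ with $\alpha$, $u$ with $u^*$, and $\mu$ with $\nu$. Put $c=nu-u^*$ and $c^*=nu^*-u$.

**Proof of Theorem A(1).** *Invariance.* The map $x\mapsto g\cdot x$ has Jacobian $o^*(gx)^{-(n+1)}$, and
$$\alpha_{gp}(g\cdot x)=e^{-u^*(g,p)}\alpha_p(x)/o^*(gx).$$
Differentiating at $\xi_p$ shows that the normal direction is stretched by $e^{-u-u^*}|y_p|/|y_{gp}|$. Since $d\mu=dS/|y_p|$, the area formula and duality give
$$d\mu(gq)=e^{-c(g,q)}d\mu(q),\qquad d\nu(gp)=e^{-c^*(g,p)}d\nu(p).\tag{4}$$
By (3), $G(gp,gq)=e^{c^*(g,p)+c(g,q)}G(p,q)$, which is the GPS identity of [FK]. So $\Theta$ is invariant.

Let $v(p,q,s)$ be the unit vector pointing to $\xi_q$ and based at
$$\big[e^{2s}\xi_q+\xi_p/\langle q,p\rangle\big].\tag{5}$$
The map $v:\mathcal G\times\mathbb R\to S\Omega$ is continuous, proper and onto, and it carries translation in $s$ to the flow. By (3) it is equivariant for the *Hilbert action*
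$$g(p,q,s)=\big(gp,\,gq,\,s+\tfrac12(u+u^*)(g,q)\big).$$
By definition, $\tilde m=v_*(\Theta\otimes ds)$.

*Formula (2).* Fix $p$ and write $x=(1-t)\xi_p+t\xi_q$. Polar coordinates at $\xi_p$ give $dx=t^{n-1}\langle q,p\rangle\,dt\,d\mu(q)$. Also $\alpha_p(x)=t\langle p,q\rangle$. Hence
$$d\Theta\,\frac{dt}{t}=\alpha_p(x)^{-n}\,dx\,d\nu(p).$$
The velocity of $x$ with respect to $\log t$ is $x-\xi_p$, so
$$\int H\,d\tilde m=\iint H(x,x-\xi_p)\,\alpha_p(x)^{-n}\,d\nu(p)\,dx.$$

The radial projection $\partial\Omega^\circ\to\partial K_x$ is $y_p\mapsto y_p/\alpha_p(x)$. It sends $\alpha_p(x)^{-n}d\nu$ to the cone measure $F_x(\mathbf n)\,dS$, where $F_x$ is the support function of $K_x$. At the image point, $\xi_p-x$ is an outer normal with $F_x(\xi_p-x)=1$. Therefore
$$\int H(x,x-\xi_p)\,\alpha_p(x)^{-n}\,d\nu(p)=\int_{\partial K_x}H(x,-\mathbf n)\,dS.\tag{6}$$
This proves (2).

*Mass.* We have $K_x=\{-d_x\log\alpha:\alpha\in\overline{\Omega^*}\}$. So the pullback of $K_{g\cdot x}$ is a translate of $K_x$, and the densities defining $A$ and $B$ are invariant. The function $F_x$ is the Funk norm, and the Hilbert norm is $\frac12(F_x(w)+F_x(-w))$. Moreover
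$$\int F_x(\mathbf n)\,dS=n\operatorname{vol}K_x,\quad \int F_x(-\mathbf n)\,dS=nV(K_x,\dots,K_x,-K_x),\quad\int\mathbf n\,dS=0.\tag{7}$$
This gives the mass.

Finally, $-K_x$ lies in a translate of $nK_x$. So the density of $A+B$ is comparable to $\operatorname{vol}(K_x-K_x)$, which is a constant multiple of the Holmes–Thompson density of the Hilbert metric. ∎

Taking $x=o$ and $H$ linear in (6) gives
$$\int\langle q,p\rangle\,d\nu(p)=\|\nu\|\quad\text{for every }q.\tag{8}$$
If $\xi_q$ is smooth, then $(p,q)\in\mathcal G$ exactly when $\langle q,p\rangle>0$. Hence the $q$-marginal of $\Theta$ has the same null sets as $\mu$.

**Proof of Theorem A(2).** By Poincaré recurrence, (8) and (H1), for almost every $\xi\in\partial\Omega$ the ray $[o,\xi)$ returns to some compact subset of $M$ at arbitrarily large times.

The image of $\nu$ in $\partial\Omega$ is equivalent to the Gauss curvature measure. The absolutely continuous part of that measure has the Alexandrov Gauss curvature as its density [Hu]. If this part is nonzero, some $\xi$ as above is a point of second-order differentiability with positive curvature.

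Choose affine coordinates $(y,h)$ at $\xi$ in which the ray lies on the $h$-axis and the boundary is $h=|y|^2+o(|y|^2)$. The images of $(\Omega,(0,\varepsilon))$ under $(y,h)\mapsto(y/\sqrt\varepsilon,h/\varepsilon)$ converge to a pointed paraboloid. By (H4), $\Omega$ is an ellipsoid. ∎

## 3. Regular points

Call $b\in\mathcal N$ regular if $\xi_b$ is regular. This is equivalent to $\langle b,p\rangle\langle p,b\rangle>0$ for all $p\ne b$, so the notion is self-dual. If $b$ is regular, then $(b,p)\in\mathcal G$ for all $p\neq b$.

A regular $b$ is the only point of $\mathcal N$ over $\xi_b$, and the only one over $\alpha_b$. Hence **regular points lie in the supports of both $\mu$ and $\nu$.**

**Lemma 3.1.** Suppose that $g_k^{-1}\cdot o\to\xi_b$ with $b$ regular. Along a subsequence there is $a\in\mathcal N$ with
$$e^{-\omega(g_k)}g_k\to\xi_a\otimes\alpha_b,\qquad e^{-\omega(g_k^{-1})}g_k^{-1}\to\xi_b\otimes\alpha_a.$$
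In particular $g_k\cdot o\to\xi_a$ and $g_k^{-1}\cdot o^*\to\alpha_b$. For every $q\ne b$,
$$g_kq\to a,\qquad c(g_k,q)-J(g_k)\to-\log G(b,q).$$

*Proof.* By (H2) the two normalized sequences subconverge to maps $L,L'$ preserving $\overline{\mathcal C}$. We have $LL'=L'L=0$ and $L'o=\xi_b$.

For $x\in\Omega$ we have $0\le L'x\le C\xi_b$. Since $\xi_b$ is extreme, $L'=\xi_b\otimes\alpha$ with $\alpha\in\overline{\Omega^*}$.

For $\beta\in\Omega^*$, the form $\beta\circ L$ is nonnegative on $\Omega$ and vanishes at $\xi_b$. It is therefore a multiple of $\alpha_b$, and $L=\xi\otimes\alpha_b$ with $\xi\in\overline\Omega$.

Now $L'L=0$ gives $\alpha(\xi)=0$. Take $a=(\xi,\alpha)$. The remaining assertions follow by evaluating the two limits. ∎

Let $g$ have rank one, with repelling and attracting points $g^-,g^+\in\mathcal N$. Applying the lemma to the powers of $g$ gives
$$g^kq\to g^+\ \text{ for }q\ne g^-,\qquad c(g,g^+)=\lim_k J(g^k)/k=\chi(g).\tag{9}$$

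**Lemma 3.2.** Let $b\ne a$ be regular. Then $(b,a)$ has a neighbourhood $U\subset\mathcal G$ with the following property. Suppose that $(p,q)\in U$ and $g_k(p,q,s+t_k)\to(p,q,s)$ for the Hilbert action. If $t_k\to+\infty$, then $q$ is regular. If $t_k\to-\infty$, then $p$ is regular.

*Proof.* Being joined by a chain of two, possibly trivial, boundary segments is a closed condition. It fails for $(\xi_b,\xi_a)$ in $\partial\Omega$ and for $(\alpha_b,\alpha_a)$ in $\partial\Omega^*$. Choose $U$ so that it fails on both sides throughout $U$.

Let $t_k\to+\infty$; the other case is the same. The base points $x_k$ of $v(p,q,s+t_k)$ tend to $\xi_q$, and $g_k\cdot x_k$ converges in $\Omega$.

Suppose that $\xi_q$ lies in a nontrivial boundary segment, and let $\eta\ne\xi_q$ be an endpoint of a maximal one. We may assume $g_k\cdot\eta\to\eta'$. Then $[\xi_q,\eta']\subset\partial\Omega$, so $[\xi_p,\eta']$ meets $\Omega$ by the choice of $U$. Thus the midpoints of $[g_k\cdot\xi_p,g_k\cdot\eta]$ converge in $\Omega$.

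Their preimages $z_k\in(\xi_p,\eta)$ stay at bounded distance from $x_k$. By (H1), a limit $z\in[\xi_p,\eta]$ satisfies $z\le C\xi_q$ and $\xi_q\le Cz$. A supporting form vanishing on $[\xi_q,\eta]$ is positive at $\xi_p$ and vanishes at $z$, so $z=\eta$. Then $C\eta-\xi_q\in\overline{\mathcal C}$ extends the segment beyond $\eta$, a contradiction.

Apply the same argument in $\Omega^*$, using the equivariant base point $[e^{2s}\alpha_q+\alpha_p/\langle p,q\rangle]$. It shows that $\alpha_q$ lies in no nontrivial segment of $\partial\Omega^*$. Hence $\xi_q$ is smooth. ∎

**Proposition 3.3 (Theorem B(3)).** If $M$ has finite volume and rank one, then $\mu$ and $\nu$ are concentrated on regular points.

*Proof.* Let $g\in\Gamma$ have rank one, and let $U^-\times U^+$ be a neighbourhood of $(g^-,g^+)$ as in Lemma 3.2. Both $\nu(U^-)$ and $\mu(U^+)$ are positive.

The space $\Gamma\backslash(\mathcal G\times\mathbb R)$ has finite measure by Theorem A. By Poincaré recurrence and Lemma 3.2, $\mu$-almost every point of $U^+$ and $\nu$-almost every point of $U^-$ is regular.

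By (9), the sets $g^{-k}U^+$ cover all of $\mathcal N$ except possibly the regular point $g^-$. Quasi-invariance (4) gives the claim for $\mu$. The sets $g^kU^-$ give it for $\nu$. ∎

**Lemma 3.4.** Suppose that $g_k\in\Gamma$, $g_k^{-1}\cdot o\to\xi_b$ and $g_k\cdot o\to\xi_a$, with $a\ne b$ regular. Then $g_k$ has rank one for large $k$, and
$$(g_k^-,g_k^+)\to(b,a),\qquad\chi(g_k)-J(g_k)\to-\log G(b,a).$$

*Proof.* The limits in Lemma 3.1 hold along the whole sequence. They have rank one as matrices, with positive traces $\langle b,a\rangle$ and $\langle a,b\rangle$. So $g_k$ and $g_k^{-1}$ eventually have simple dominant eigenvalues, asymptotic to $e^{\omega(g_k)}\langle b,a\rangle$ and $e^{\omega(g_k^{-1})}\langle a,b\rangle$. This gives the last limit.

The two corresponding spectral projectors preserve $\overline{\mathcal C}$ and annihilate each other. They are therefore multiples of $\xi_{q_k}\otimes\alpha_{p_k}$ and $\xi_{p_k}\otimes\alpha_{q_k}$, where $p_k,q_k\in\mathcal N$ are fixed by $g_k$ and tend to $b,a$. The flow line over $(p_k,q_k)$ is periodic modulo $\Gamma$. By Lemma 3.2, both points are regular for large $k$. ∎

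**Remark 3.5.** In finite volume, the existence of two regular points implies rank one. Indeed, recurrence near that pair gives distinct regular $p,q$ and elements with $g_k^{-1}\cdot o\to\xi_q$ and $g_kp\to p$. Lemmas 3.1 and 3.4 then apply. In particular, strictly convex manifolds of finite volume have rank one.

## 4. Mixing and the proof of Theorem B

We need mixing for two parametrizations. Let $\kappa=\kappa_1u+\kappa_2u^*$ with $\kappa_1+\kappa_2\ne0$. The *$\kappa$-action* is $g(p,q,s)=(gp,gq,s+\kappa(g,q))$. Let $Y_\kappa$ be the quotient by $\Gamma$, with the measure induced by $\Theta\otimes ds$.

Call $\kappa$ *admissible* if:

- the $\kappa$-action is conjugate to the Hilbert action by a homeomorphism that fixes $(p,q)$ and is increasing in $s$;
- $Y_\kappa$ has finite measure.

**Proposition 4.1.** If $M$ has finite volume and rank one, and $\kappa$ is admissible, then translation in $s$ is mixing on $Y_\kappa$.

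*Proof.* By Proposition 3.3, $\Theta$ is equivalent to $\nu\otimes\mu$ on $\mathcal N^2$. Put
$$[p,q]=\kappa_1\log\langle p,q\rangle+\kappa_2\log\langle q,p\rangle.$$
By (3), $g$ changes $s+[p,q]$ by $-(\kappa_1u^*+\kappa_2u)(g,p)$, which does not involve $q$. Let $H^+$ and $H^-$ be the closed subspaces of real $L^2(Y_\kappa)$ consisting of functions of $(q,s)$ and of $(p,s+[p,q])$, respectively. Let $U_t$ denote the flow on $L^2$.

*Step 1: weak limits.* Let $f\in C_c(Y_\kappa)$, let $q$ be regular, and let $p,p'\ne q$. We claim that
$$f(p,q,s+t)-f(p',q,s+t)\to0\qquad(t\to+\infty).$$
Otherwise the difference is bounded away from zero along some $t_k\to+\infty$. After passing to a subsequence and possibly exchanging $p$ and $p'$, there are $g_k\in\Gamma$ such that $g_k(p,q,s+t_k)$ converges.

By (H1), $g_k^{-1}\cdot o\to\xi_q$. By Lemma 3.1, $g_kp$ and $g_kp'$ have the same limit. So $g_k(p',q,s+t_k)$ has the same limit as $g_k(p,q,s+t_k)$, a contradiction.

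Fixing $p'$ and using dominated convergence, we see that every weak limit of $U_tf$ as $t\to+\infty$ lies in $H^+$. The same argument in the coordinate $s+[p,q]$ puts the weak limits as $t\to-\infty$ in $H^-$.

*Step 2: reduction.* Let $\Psi\perp H^+$. By Step 1 and density, $(U_tf,\Psi)\to0$ as $t\to+\infty$ for every $f\in L^2$. In particular $(U_t\Psi,\Psi)\to0$ as $|t|\to\infty$. Testing against the translates of $\Psi$ gives $U_t\Psi\to0$ weakly as $|t|\to\infty$. The same holds if $\Psi\perp H^-$. It therefore suffices to show that $H^+\cap H^-$ consists of constants.

*Step 3: periods.* Suppose that $f_q(s)=h_p(s+[p,q])$ almost everywhere. By Fubini, almost all $f_q$ and $h_p$ have the same closed group of periods $\Pi\subset\mathbb R$, and
$$[p,q]-[p',q]+[p',q']-[p,q']\in\Pi$$
for almost every quadruple. Regular points lie in both supports. By continuity, this therefore holds for all quadruples of distinct regular points.

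Exchange $(p,p')$ with $(q,q')$ and add. For fixed regular $p\ne p'$ we obtain
$$(\kappa_1+\kappa_2)\log\frac{\beta(q)}{\beta(q')}\in\Pi,\qquad\beta(q)=\frac{\langle p,q\rangle\langle q,p\rangle}{\langle p',q\rangle\langle q,p'\rangle}.$$

*Step 4: $\Pi=\mathbb R$.* Project $\partial\Omega$ radially from a point of $(\xi_p,\xi_{p'})$ onto a sphere. By Fubini and Proposition 3.3, some half-plane bounded by the line $\xi_p\xi_{p'}$ contains uncountably many regular points.

Write these points as $[w+x\xi_p+y\xi_{p'}]$, with a fixed $w\in\ker\alpha_p\cap\ker\alpha_{p'}$ and $x,y>0$. Then $\beta$ is a constant times $\varrho\,y/x$, where $\varrho=\langle q,p\rangle/\langle q,p'\rangle>0$.

For two distinct such points with $x_1\le x_2$, the inequalities $\langle q_1,q_2\rangle\ge0$ and $\langle q_2,q_1\rangle\ge0$ read
$$\varrho_2(x_2-x_1)\le y_1-y_2\le\varrho_1(x_2-x_1).$$
Hence $x_1<x_2$, $y_1>y_2$ and $\varrho_1\ge\varrho_2$, so $\beta(q_1)>\beta(q_2)$. Thus $\Pi$ is uncountable, and $\Pi=\mathbb R$.

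Our function now depends only on $q$, and also only on $p$. It is constant. ∎

**Proof of Theorem B(1).** In rank one, apply Proposition 4.1 to $\kappa=\frac12(u+u^*)$. The flow on $SM$ is a factor of the flow on $Y_\kappa$.

Otherwise $\Omega$ is irreducible and symmetric [Zi]. The identity component $\mathsf G$ of $\operatorname{Aut}(\Omega)$ is then simple and of finite index. It is transitive on pairs consisting of a point of $\Omega$ and an extreme point [FaK, Chapter IV].

For $\nu$-almost every $p$, the form $\alpha_p$ vanishes at only one point of $\overline\Omega$, so $\xi_p$ is extreme. Thus $\tilde m$ is a $\mathsf G$-invariant measure on a single flow-invariant orbit $\mathsf Gv_0$, with compact stabilizer.

Write $\phi_tv_0=g_tv_0$. Then $g_t\to\infty$ and $\phi_t(gv_0)=gg_tv_0$. By the Howe–Moore theorem [HM], matrix coefficients of mean-zero functions in $L^2((\Gamma\cap\mathsf G)\backslash\mathsf G)$ vanish at infinity. This gives mixing. ∎

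**Proof of Theorem B(2).** A vector $v(p,q,s)$ with $\xi_q$ smooth determines $P(v)=(q,s)$. We first show that two vectors with the same value of $P$ are forward asymptotic.

By (5), their rays are $[e^{2t}\xi_q+w]$ and $[e^{2t}\xi_q+w']$ with $\alpha_q(w)=\alpha_q(w')=1$. Smoothness gives $\mathcal C+\mathbb R\xi_q=\{\alpha_q>0\}$. So for every $\varepsilon>0$ and all large $t$,
$$e^{2t}\xi_q+w'\le(1+\varepsilon)(e^{2t}\xi_q+w),$$
and symmetrically. By (H1) the distance between the rays tends to zero.

Lift $\rho$ to a fundamental domain in $S\Omega$. The Lebesgue class on $S\Omega$ is that of $dx\,d\mu(q)$. Polar coordinates at $\xi_q$ therefore show that $P_*\rho=f(q,s)\,d\mu\,ds$ for some $f$. By (8),
$$\rho'=v_*\big(\|\nu\|^{-1}f(q,s)\langle q,p\rangle\,d\nu(p)\,d\mu(q)\,ds\big)$$
is a probability measure with $\rho'\ll\tilde m$ and $P_*\rho'=P_*\rho$.

Disintegrating over $P$, we can couple $\rho$ and $\rho'$ so that almost all coupled vectors are forward asymptotic. Both convergence statements hold for $\rho'$, by Birkhoff's theorem and by mixing. They pass to $\rho$ through the coupling, because test functions in $C_c(SM)$ are uniformly continuous.

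Finally, a $\Gamma$-invariant subset of $\partial\Omega$ defines a flow-invariant subset of $SM$. By ergodicity and (8), it is null or conull. ∎

## 5. Shadows and entropy

From now on $M$ is closed and $\Omega$ is irreducible. Irreducibility is automatic in rank one, since a reducible domain has no regular point.

Let $\mathcal B_r(g)$ be the Hilbert ball of radius $r$ about $g\cdot o$, and let $\mathcal B_r=\mathcal B_r(\mathrm{id})$. Fix $R$ with $\Gamma\cdot\mathcal B_R=\Omega$. Note that
$$D_j(g)=j\log\|g\|+(n+1-j)\log\|g^{-1}\|-2\log\|\Lambda^jg\|,\qquad D_n=J+O(1).\tag{10}$$

The next lemma is due to Tamburelli [Ta], who uses affine spheres. We give a short different proof.

**Lemma 5.1.** There are $\varepsilon,C>0$ with $D_j(g)\ge\varepsilon|g|-C$ for all $g\in\Gamma$.

*Proof.* We first show that $D_j\to\infty$ on $\Gamma$. Otherwise, along an escaping sequence, $g/\|g\|\to L$ and $g^{-1}/\|g^{-1}\|\to L'$, of ranks at least $j$ and $n+1-j$. Since $L'L=0$, we have $E:=\operatorname{im}L=\ker L'$.

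The cone $\mathcal C_1=\overline{\mathcal C}\cap E$ contains $L\mathcal C$, so it has interior in $E$. Let $\mathcal C_2$ be the projection of $\mathcal C$ along $E$ to a complement $E'$. It is linearly isomorphic to $L'\mathcal C\subset\overline{\mathcal C}$, so its closure contains no line.

As $\delta\to0$, the cones $\{(x,y)\in E\oplus E':(x,\delta y)\in\mathcal C\}$ converge to $\mathcal C_1\oplus\overline{\mathcal C_2}$. One inclusion is clear. For the other, let $x$ be interior to $\mathcal C_1$ and $(x_0,y)\in\mathcal C$. Then $(x,\delta y)=\delta(x_0,y)+(x-\delta x_0,0)\in\mathcal C$ for small $\delta$. By (H4), $\Omega$ is reducible, a contradiction.

Now fix a large $\ell$ and cut $[o,g\cdot o]$ into $N=\lfloor|g|/\ell\rfloor$ equal pieces. This gives $g=h_1\cdots h_N$ with $|h_i|\ge\ell-2R$ and $\sum|h_i|\le|g|+2RN$.

By (H2), the first two logarithms in (10) are additive on this product up to $O(N)$, uniformly in $\ell$. The third is subadditive. So $D_j(g)\ge\sum D_j(h_i)-O(N)\ge N$ if $\ell$ is large enough. ∎

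Define the shadow $O_r(g)=\{q\in\mathcal N:[o,\xi_q)\cap\mathcal B_r(g)\ne\emptyset\}$. By (H1), if a geodesic ending at $\xi_q$ meets $\mathcal B_r$ and later $\mathcal B_r(g)$, then $q\in O_{2r}(g)$.

**Lemma 5.2.** Fix $r>0$.

1. For $q\in O_r(g)$ we have $c(g,g^{-1}q)=J(g)+O(1)$.
2. We have $\mu(O_r(g))\asymp e^{-J(g)}$.
3. The shadows with $J(g)\in[T,T+1]$ have multiplicity bounded independently of $T$. So do those with $|g|\in[T,T+1]$. In particular $\#\{g\in\Gamma:J(g)\le T\}\le Ce^T$.

*Proof.* (1) Put $z=g^{-1}\cdot o$ and $q'=g^{-1}q$. The ray $[z,\xi_{q'})$ meets $\mathcal B_r$, so $e^{-2r}o\le z+\xi_{q'}$. Applying $\alpha_{q'}$ and $o^*\circ g$ gives
$$u^*(g,q')\ge\omega(g^{-1})-2r,\qquad e^{u(g,q')}\ge e^{\omega(g)-2r}-e^{-\omega(g^{-1})}.$$
Together with the upper bounds from (H2), this proves (1) outside a finite set of $g$, which suffices.

(2) The cone with apex $z$ over $g^{-1}O_r(g)$ contains $\mathcal B_r$. Its volume is
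$$\frac1n\int_{g^{-1}O_r(g)}\alpha_q(z)\,d\mu(q)\le C\mu(g^{-1}O_r(g)).$$
So $\mu(g^{-1}O_r(g))\asymp1$. Now use part (1) and equation (4).

(3) Suppose that a ray from $o$ meets $\mathcal B_r(g)$ and then $\mathcal B_r(h)$. Then $|h|=|g|+|g^{-1}h|+O(1)$, and so $J(h)=J(g)+J(g^{-1}h)+O(1)$. In both cases $g^{-1}h$ lies in a fixed finite set, by Lemma 5.1 in the first case. The counting bound follows from (2). ∎

Let $\varphi(x)=\int_{\mathcal C^*}e^{-\alpha(x)}d\alpha$ be the characteristic function of the cone [FaK, Chapter I]. It is smooth, invariant, homogeneous of degree $-(n+1)$, and tends to infinity at $\partial\mathcal C$. The Hessian of $\log\varphi$ is positive definite, and $-d\log\varphi$ is an equivariant diffeomorphism onto the dual cone $\mathcal C^*$. In particular $\Gamma$ acts cocompactly on $\Omega^*$.

With $x$ the base point of $v(p,q,s)$, put
$$\tau(p,q,s)=\log\frac{\alpha_p(x)^n\,\alpha_q(x)\,\varphi(x)}{\langle p,q\rangle^n}.$$
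By (3), the Hilbert action of $g$ adds $c(g,q)$ to $\tau$. The derivative $\partial_s\tau$ is therefore invariant. It equals the continuous function
$$\Phi(x,w)=nF_x(-w)-F_x(w)+d_x\log\varphi(w)$$
on $S\Omega$. By (2) and (7),
$$Z:=\int\Phi\,dm=n(nA-B).\tag{11}$$

Suppose that $v$ is based in $\mathcal B_r$ and $\phi_Tv$ is based in $\mathcal B_r(g)$, with $T\ge0$. Since $\tau$ is bounded on compact sets, Lemma 5.2(1) gives
$$\int_0^T\Phi(\phi_tv)\,dt=J(g)+O(1).\tag{12}$$

By Lemma 5.1, for large $\ell$ the average $\bar\tau=\ell^{-1}\int_0^\ell\tau(p,q,s+t)\,dt$ has $s$-derivative between two positive constants. It conjugates the Hilbert action to the $c$-action. Hence **$c$ is admissible, and $Y_c$ is compact with total mass $Z$.**

**Proof of Theorem C.** Put $\bar h=\int\Phi\,d\bar m=2(nA-B)/(A+B)$. Measure the distance between unit vectors by the maximal distance of their base points over $0\le t\le1$.

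The measure $\bar m$ is ergodic for $\phi_1$. Katok's formula [Ka, Theorem 1.1] says that
$$h(\bar m)=\lim_{\varepsilon\to0}\limsup_{T\to\infty}\frac1T\log N(T,\varepsilon),$$
where $N(T,\varepsilon)$ is the least number of $(T,\varepsilon)$-Bowen balls covering a set of measure at least $1/2$.

Fix $\eta>0$. The set $E_T$ where $|\int_0^T\Phi\circ\phi_t\,dt-\bar hT|\le\eta T$ has measure tending to one. Lift $v\in E_T$ to a vector based in $\mathcal B_R$, and choose $g$ with $\phi_Tv$ based in $\mathcal B_R(g)$.

By (12) and Lemma 5.2(3), at most $Ce^{(\bar h+\eta)T}$ elements $g$ occur. By (H3), the vectors with a given $g$ are covered by $C(\varepsilon)$ Bowen balls. So $h(\bar m)\le\bar h+\eta$.

Conversely, for small $\varepsilon$, a Bowen ball containing such a $v$ lifts to a set of vectors based in $\mathcal B_{R+1}$ with forward endpoints in $O_{2R+2}(g)$. The function $G$ is bounded on geodesics meeting $\mathcal B_{R+1}$. So this ball has measure at most $Ce^{-J(g)}\le C'e^{-(\bar h-\eta)T}$. Hence $h(\bar m)\ge\bar h-\eta$. ∎

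## 6. Proof of Theorem D

Assume that $M$ is closed and has rank one. We identify a regular $p$ with $\xi_p$.

### 6.1 Orbit points

On $\overline\Omega\times\overline\Omega\times\mathbb R$ put
$$\Lambda_T=e^{-T}\sum_{g\in\Gamma}\delta_{z_T(g)},\qquad z_T(g)=(g^{-1}\cdot o,\ g\cdot o,\ J(g)-T).$$
Lemma 5.2 gives $\Lambda_T\{r\le r_0\}\le Ce^{r_0}$, where $r$ is the last coordinate. Let $\Lambda$ be a vague limit along some sequence $T\to\infty$. This tail bound and the extended continuous mapping theorem give the following principle.

**(P)** Let $w_T(g)$ be uniformly bounded and vanish unless $J(g)\le T+C$. Suppose that, for $\Lambda$-almost every $z$, we have $w_T(g_T)\to w(z)$ whenever $z_T(g_T)\to z$ along a subsequence. Then $e^{-T}\sum_gw_T(g)\to\int w\,d\Lambda$.

**Proposition 6.1.** $\Lambda_T\to Z^{-1}\,\nu\otimes\mu\otimes e^rdr$ vaguely.

*Proof.* We first show that the first two coordinates are $\Lambda$-almost surely regular. Fix a bounded open interval $I$ and a compact set $K$ of regular points with $\mu(\mathcal N\setminus K)<\varepsilon$.

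By Lemma 5.2, the elements with $J(g)-T\in I$ and $O_R(g)\cap K=\emptyset$ contribute at most $C_I\varepsilon$ to $\Lambda_T$. For the other elements with $J(g)-T\in I$, the Euclidean distance from $g\cdot o$ to $K$ tends to zero, by (H1) and compactness. This proves the claim for the second coordinate.

For the first coordinate, apply the same argument to $g^{-1}$ acting on $\Omega^*$. The dual version of $J$ takes the value $J(g)$ at $g^{-1}$. The dual of Lemma 3.1 converts $g^{-1}\cdot o^*\to\alpha_b$ into $g^{-1}\cdot o\to\xi_b$.

Next choose $\theta_1,\theta_2\in C_c(\mathcal G)$ with
$$\int(\theta_1G)(p,q)\,d\nu(p)=1\ \text{ for all }q,\qquad\int(\theta_2G)(p,q)\,d\mu(q)=1\ \text{ for all }p.$$
They exist by compactness and normalization, since every point of $\mathcal N$ is joined to some regular point. For $f_1,f_2\in C_c(\mathcal N\times\mathbb R)$ put
$$\psi_1=\theta_1(p,q)f_1(q,s),\qquad\psi_2=\theta_2(p,q)f_2\big(p,\,s-\log G(p,q)\big).$$

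Use the $c$-action, and let $I_g(T)=\int\psi_1(p,q,s)\,\psi_2(g^{-1}(p,q,s+T))\,d\Theta\,ds$. Mixing on $Y_c$ gives
$$\sum_gI_g(T)\to Z^{-1}\int f_1\,d\mu\,ds\int f_2\,d\nu\,ds.\tag{13}$$
Substituting $q=gq'$ and using (4),
$$e^TI_g(T)=\int(\psi_1G)(p,gq',s)\ \psi_2\big(g^{-1}p,q',s+T-c(g,q')\big)\,e^{T-c(g,q')}\,d\nu(p)\,d\mu(q')\,ds.$$

Where the integrand is nonzero, $s$ and $T-c(g,q')$ are bounded. Also $gq'$ lies in a shadow of $g$ of fixed radius, so $J(g)=T+O(1)$.

Suppose that $z_T(g)\to(b,a,r)$ with $a,b$ regular. For $q'\ne b$ and $p\ne a$, Lemma 3.1 gives
$$gq'\to a,\qquad g^{-1}p\to b,\qquad T-c(g,q')\to-r+\log G(b,q').$$
The measures $\mu,\nu$ have no atoms on $\mathcal N$. By dominated convergence,
$$e^TI_g(T)\to e^{-r}\int f_1(a,s)f_2(b,s-r)\,ds.$$

By (P), the $\Lambda$-integral of this function equals the right side of (13). Take each $f_i$ to be a function on $\mathcal N$ times a function on $\mathbb R$, and let one of the functions on $\mathbb R$ run through an approximate identity. We obtain $e^{-r}\Lambda=Z^{-1}\nu\otimes\mu\otimes dr$. ∎

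Evaluating on $\{r\le0\}$ gives $\#\{J\le T\}\sim Z^{-1}\|\mu\|\|\nu\|e^T$. Since $\|\mu\|=n\operatorname{vol}\Omega$ and $\|\nu\|=n\operatorname{vol}\Omega^\circ$, this is the second assertion of Theorem D.

### 6.2 Rank-one classes

Choose $\psi\ge0$ in $C_c(\mathcal G\times\mathbb R)$ with $\sum_g\psi\circ g=1$ for the $c$-action. Put $\theta=\int\psi\,ds$, so that $\int\theta\,d\Theta=Z$.

If $\gamma$ has rank one, the stabilizer of $(\gamma^-,\gamma^+)$ acts freely and properly on a line. It is therefore infinite cyclic, and it is the centralizer of $\gamma$. Let $\gamma_0$ be the generator of which $\gamma$ is a positive power. Unfolding and (9) give
$$\sum_{g\in[\gamma]}\theta(g^-,g^+)=\chi(\gamma_0).$$

Let $w_T(g)=\theta(g^-,g^+)$ if $g$ has rank one and $\chi(g)\le T$, and let $w_T(g)=0$ otherwise. When $w_T(g)\ne0$, the axis of $g$ passes within bounded distance of $o$, so $J(g)=\chi(g)+O(1)$ by Lemma 5.2(1).

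By Lemma 3.4, (P) applies with $w(b,a,r)=\theta(b,a)\mathbf 1_{\{r\le\log G(b,a)\}}$. Hence
$$e^{-T}\sum_{\substack{[\gamma]\text{ rank one}\\ \chi(\gamma)\le T}}\chi(\gamma_0)\ \longrightarrow\ Z^{-1}\int\theta\,G\,d\nu\,d\mu=1.$$

The periods of $Y_c$ are bounded below. So there are $O(Te^{T/2})$ non-primitive rank-one classes with $\chi\le T$. Partial summation now shows that the number of rank-one classes with $\chi\le T$ is asymptotic to $e^T/T$.

### 6.3 The other classes

We show that the remaining classes with $\chi\le T$ number $O(e^{(1-\delta)T})$ for some $\delta>0$.

By [CLT, Proposition 2.1],
$$\ell(\gamma):=\inf_xd(x,\gamma\cdot x)=\tfrac12\log(\lambda_1/\lambda_{n+1})(\gamma).$$
So every class has a representative with $|\gamma|\le\ell(\gamma)+2R+1$. Call such a representative *short*. For short $\gamma$, both inequalities $\log\lambda_1(\gamma^{\pm1})\le\log\|\gamma^{\pm1}\|$ are equalities up to $O(1)$. Thus $J(\gamma)=\chi(\gamma)+O(1)$.

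Fix distinct regular points $b,a$, and let $v_0=v(b,a,0)$.

*Claim.* There are an open neighbourhood $W$ of $v_0$ and a number $L_0$ with the following property. If $\gamma$ is short and not of rank one, then no tangent vector of the oriented segment $[o,\gamma\cdot o]$ at distance at least $L_0$ from both ends lies in $\Gamma W$.

Suppose not. Then there are short elements $\gamma_k=h_kh_k'$, not of rank one, such that $[h_k^{-1}\cdot o,h_k'\cdot o]$ has a tangent vector tending to $v_0$ whose distances to both ends tend to infinity. Hence $h_k^{-1}\cdot o\to\xi_b$ and $h_k'\cdot o\to\xi_a$. The conjugate $g_k=h_k'h_k$ satisfies
$$|g_k|\ge\ell(\gamma_k)\ge|h_k|+|h_k'|-O(1).$$
Since $h_ko\le Ce^{\omega(h_k)}o$, (H2) gives $g_k\cdot o\le C'\,h_k'\cdot o$. By (H1), $g_k\cdot o\to\xi_a$. Likewise $g_k^{-1}\cdot o\to\xi_b$. By Lemma 3.4, $g_k$ eventually has rank one. This contradiction proves the claim.

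For an integer $L\ge1$, let $\Sigma_L$ be the set of $g$ such that some straight segment of length $L$ from $\mathcal B_R$ to $\mathcal B_R(g)$ has no tangent vector in $\Gamma W$. Put $S_L=\sum_{g\in\Sigma_L}e^{-J(g)}$. Cutting segments and using (H2) gives $S_{L+L'}\le CS_LS_{L'}$. Lemma 5.2 gives
$$S_L\le C\mu(E_L),\qquad E_L=\bigcup_{g\in\Sigma_L}O_R(g).$$

If a regular $q$ lies in infinitely many $E_L$, then by (H1) the corresponding segments subconverge to a ray that ends at $\xi_q$ and avoids $\Gamma W$. But $\tilde m(W)>0$. Moreover, by Theorem B(2) and its proof, for $\mu$-almost every $q$ every ray ending at $\xi_q$ equidistributes. Hence $\mu(\limsup E_L)=0$, and so $S_L\to0$. Submultiplicativity upgrades this to $S_L\le Ce^{-\varepsilon L}$.

By the claim, all but finitely many short elements that are not of rank one have the form $hgh'$, with $g\in\bigcup_L\Sigma_L$ and $h,h'$ in a fixed finite set. Since $J\le CL$ on $\Sigma_L$, the sum of $e^{-(1-\delta)\chi(\gamma)}$ over these elements converges for small $\delta>0$. This gives the required bound and proves Theorem D. ∎

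## 7. Proof of Theorem E

We compare the series with curvature integrals over the level sets of $f=\log\varphi|_\Omega$.

We need one fact from linear algebra. If $Q$ is a positive definite form and $\zeta$ is a unit covector, then
$$\det(Q|_{\ker\zeta})=\det Q\cdot Q^{-1}(\zeta).$$
Suppose that $1/Q^{-1}(\zeta)$ is comparable to the least, or to the greatest, eigenvalue of $Q$. Then this identity and Cauchy interlacing show that the eigenvalues of $Q|_{\ker\zeta}$ are comparable to the remaining eigenvalues of $Q$.

Let $x\in\mathcal B_R(g)$ with $|g|$ large, and write $\sigma_i=\sigma_i(g)$. Then $x=gy/t$ with $y\in\mathcal B_R$ and $t=o^*(gy)\asymp\sigma_1$. Let $Q$ be the Hessian of $\log\varphi$ at $x$, on $\mathbb R^{n+1}$. Invariance and homogeneity give
$$f(x)=(n+1)\log\sigma_1+O(1),\qquad d_x\log\varphi=t\,(d_y\log\varphi)\circ g^{-1},\qquad Q(w)\asymp\sigma_1^2|g^{-1}w|^2.$$

The form $-d_y\log\varphi$ lies in a compact subset of $\mathcal C^*$, so $|d_x\log\varphi|\asymp\sigma_1/\sigma_{n+1}$. Since $d_x\log\varphi(x)=-(n+1)$, also $|d_xf|\asymp\sigma_1/\sigma_{n+1}$.

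The eigenvalues of $Q$ are comparable to $(\sigma_1/\sigma_i)^2$ for $1\le i\le n+1$. We restrict $Q$ twice.

- We have $Q^{-1}(o^*)\asymp\sigma_1^{-2}|o^*\circ g|^2\asymp1$. So the restriction $Q'$ to $\ker o^*$, which is the Hessian of $f$, loses the eigenvalue with $i=1$.
- We have $Q'^{-1}(d_xf)\le Q^{-1}(d_x\log\varphi)\asymp1$. With the estimate for $|d_xf|$, this shows that the further restriction to $\ker d_xf$ loses the eigenvalue with $i=n+1$.

Dividing by $|d_xf|$, we find that the principal curvatures of the level set of $f$ at $x$ are comparable to $\sigma_1\sigma_{n+1}/\sigma_i^2$ for $2\le i\le n$.

Let $e_k(x)$ be the $k$-th elementary symmetric function of these curvatures. It is comparable to the product of the $k$ largest. Since $\operatorname{vol}\mathcal B_R(g)\asymp\sigma_1^{-(n+1)}$ and $\prod\sigma_i=1$,
$$\int_{\mathcal B_R(g)}e_{n-j}\,|df|\,dx\ \asymp\ \prod_{i=2}^n\frac{\sigma_i}{\sigma_1}\prod_{i=j+1}^n\frac{\sigma_1\sigma_{n+1}}{\sigma_i^2}\ =\ e^{-D_j(g)}.\tag{14}$$

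Fix $t_0>\min f$. The integral $\int_{\{f=t\}}e_{n-j}\,dS$ is a constant times the $(j-1)$-st intrinsic volume of the convex body $\{f\le t\}$. By monotonicity of intrinsic volumes, it lies between two positive constants for $t\ge t_0$. By the coarea formula,
$$\int_{\{f>t_0\}}e^{-\varepsilon f}\,e_{n-j}\,|df|\,dx$$
is finite for $\varepsilon>0$ and infinite for $\varepsilon=0$.

The balls $\mathcal B_R(g)$ cover $\Omega$ with bounded multiplicity. By (14), $\sum_ge^{-D_j(g)}\sigma_1(g)^{-\varepsilon}$ therefore converges for $\varepsilon>0$ and diverges for $\varepsilon=0$. Since $D_j\ge0$, the series $\sum_ge^{-sD_j(g)}$ diverges for $s\le1$. By Lemma 5.1, $D_j\ge\varepsilon_0\log\sigma_1-C$ for some $\varepsilon_0>0$, so it converges for $s>1$. ∎
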